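\documentclass[a4paper,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\tw}{{}^{\tau}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sht}{Sht}

\title{\sffamily\bfseries Kodaira--Spencer classes and rational points in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every prime $p$ we construct a smooth projective surface $X$ over a global function field $K$ of characteristic $p$ with ample canonical bundle and non-zero Kodaira--Spencer class, such that $X(K)$ is Zariski dense. In fact every smooth projective variety over $K^{\mathrm{sep}}$ with a non-constant map to $X$ has non-zero Kodaira--Spencer class, and $X$ receives no non-constant map from an isotrivial variety or an abelian variety. This disproves the Kodaira--Spencer version of Lang's conjecture discussed by Abramovich and Voloch, and the version formulated by Gillet and R\"ossler.
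\end{abstract}

\section{Introduction}
Let $K$ be a global function field of characteristic $p$, let $\overline{K}$ be an algebraic closure of $K$ and let $k \subseteq \overline{K}$ be the algebraic closure of $\FF_p$. Varieties are assumed to be geometrically integral. We call a variety over $\overline{K}$ \emph{isotrivial} if it is the base change of a variety over $k$. Fix a non-zero derivation $\partial$ of $K$. If $Z$ is a smooth projective variety over a separable algebraic extension of $K$, then its \emph{Kodaira--Spencer class} in $H^1(Z, T_Z)$ is the obstruction to extending $\partial$ to a derivation of $\cO_Z$.

Lang \cite[p.~781]{Lang} predicted that a hyperbolic variety over a function field can have infinitely many rational points only if it has subvarieties that come from the constant field. Precise conjectures in characteristic $0$ are given by Xie and Yuan \cite{XY}, see also the survey \cite{Xie}. In characteristic $p$ the prediction was proved for curves by Samuel \cite{Samuel}. For subvarieties of abelian varieties it was proved by Hrushovski \cite{Hrushovski}, after earlier work of Abramovich and Voloch \cite{AV92}. Gillet and R\"ossler \cite{GR} dealt with varieties that have ample cotangent bundle.

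It is less clear what one should expect in general. Shioda \cite{Shioda} found unirational surfaces of general type, and Gasbarri \cite{Gasbarri} used inseparable covers to obtain non-isotrivial varieties of general type with a dense set of rational points. Two remedies have been suggested. Abramovich and Voloch \cite{AV96} consider restricting Lang's conjecture to varieties with non-zero Kodaira--Spencer class, see also \cite{Voloch}. Gillet and R\"ossler \cite[Conjecture 1.1]{GR} weaken the conclusion instead. They conjecture that a variety of general type with a dense set of rational points is dominated by an isotrivial variety. R\"ossler \cite[Conjecture 1.9]{Rossler} has proposed a refinement of this for smooth varieties.

We show that neither remedy works, even if the hypotheses are imposed on all subvarieties at once. Consider the following conditions on a smooth projective variety $X$ over $K$.
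\begin{itemize}
\item[(A)] The canonical bundle of $X$ is ample, and the cotangent bundle of $X_{\overline{K}}$ is a direct sum of nef line bundles.
\item[(B)] Every rational map to $X_{\overline{K}}$ from an isotrivial variety or from an abelian variety is constant.
\item[(C)] Let $K'/K$ be a finite separable extension and let $Z$ be a smooth projective variety over $K'$ with a non-constant morphism to $X_{K'}$. Then the Kodaira--Spencer class of $Z$ is non-zero.
\end{itemize}

\begin{theorem}
\label{tMain}
For every prime $p$ there are a global function field $K$ of characteristic $p$ and a smooth projective surface $X$ over $K$ satisfying (A), (B) and (C) such that $X(K)$ is Zariski dense in $X$.
\end{theorem}

\begin{theorem}
\label{tEvery}
Over every global function field $K$ there is a smooth projective variety that satisfies (A), (B) and (C) and has infinitely many $K$-rational points.
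\end{theorem}

Condition (C) applies to $X$ itself and to every smooth curve on $X$, so Theorem \ref{tMain} rules out the first remedy. Condition (B) shows that the conjecture of Gillet and R\"ossler is false. It also shows that the conjecture cannot be saved by discarding special subvarieties, since $X_{\overline{K}}$ contains no rational, elliptic or isotrivial curve at all. Finally, (A) shows that in the theorem of Gillet and R\"ossler it is not enough to assume that the cotangent bundle is nef with ample determinant.

The surface $X$ is a moduli space of shtukas for a quaternion algebra, with the pole at the generic point of the projective line and the zero at a closed point. These moduli spaces and their partial Frobenius maps are due to Drinfeld \cite{Drinfeld} and L.~Lafforgue \cite{Lafforgue}, and the properness that we need is due to Lau \cite{Lau}. With our choice of pole and zero, one of the partial Frobenius maps is an endomorphism over $K$, and it produces the rational points. The main work is to control all curves on $X$. Every such curve carries a family of rank two bundles parametrized by the projective line. We prove that almost all members of this family are stable, and that infinitely many are destabilized by a power of Frobenius. Families of bundles that are preserved by Frobenius were studied in another context by Laszlo \cite{Laszlo}.

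\section{Preliminaries}
\label{sPre}
Put $K_0 := \FF_p(\theta)$ and let $L$ be an algebraic closure of $K_0$. Let $C$ be the projective line over $\FF_p$ with coordinate $z$. We identify $C(L)$ with $L \cup \{\infty\}$. Unlabelled products are taken over $\FF_p$. For a scheme $S$ over $\FF_p$ we write $F$ for its absolute Frobenius, and for a sheaf $\cE$ on $C \times S$ we put
\[
\tw\cE := (\mathrm{id}_C \times F)^\ast \cE.
\]

\subsection{The moduli surface}
Fix a set $R$ of four closed points of $C$, none of which is the point $z = 0$. Let $D$ be the quaternion algebra over $\FF_p(z)$ that is ramified exactly at $R$, and let $\cD \subseteq D$ be a maximal $\cO_C$-order.

\begin{definition}
Let $S$ be a scheme over $\FF_p$ and let $a, b : S \rightarrow C \setminus R$ be morphisms. A shtuka over $S$ with pole $a$ and zero $b$ is a diagram
\[
\cE \hookrightarrow \cE' \hookleftarrow \tw\cE
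\]
of locally free right $\cD \boxtimes \cO_S$-modules of rank one, such that the cokernels of the left and the right arrow are vector bundles of rank $2$ on the graphs of $a$ and $b$ respectively.
\end{definition}

We write $\varphi : \tw\cE \dashrightarrow \cE$ for the resulting isomorphism outside the two graphs. Let $N \subseteq C \setminus R$ be a finite subscheme that is avoided by $a$ and $b$. A level $N$ structure is a trivialization of the $\cD$-module $\cE|_{N \times S}$ that is compatible with $\varphi$. Let $\Sht_N$ be the stack of shtukas with level $N$ structure for which $\cE$ has the same degree as $\cD$ on every geometric fiber of $C \times S \rightarrow S$.

\begin{theorem}
\label{tSht}
The stack $\Sht_N$ is a Deligne--Mumford stack, and the morphism
\[
(a, b) : \Sht_N \rightarrow \left(C \setminus (R \cup N)\right)^2
\]
is proper and smooth of relative dimension $2$.
\end{theorem}

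\begin{proof}
Chapter I of \cite{Lafforgue} contains everything except properness, and it shows that forgetting the level structure is finite \'etale. Properness follows from \cite[Theorem A]{Lau}. For a quaternion algebra and a simple pole and zero, the condition of that theorem reads $|R|/2 > 1$.
\end{proof}

The stack $\Sht_N$ is not empty, since over $k$ we may take $\cE = \cD \otimes k$, $a = b$ and twice the same arrow. The image of $(a, b)$ is open and closed, so $(a, b)$ is surjective.

Because $\Sht_\emptyset$ is of finite type, there is an integer $n$ such that $\mathcal{E}nd(\cE)(-n)$ has no non-zero section for any of its geometric points $\cE$. Fix $N$ of degree at least $n$ and disjoint from $R \cup \{0\}$. Then the geometric points of $\Sht_N$ have no non-trivial automorphisms, so $\Sht_N$ is an algebraic space. Define
\[
M := \text{the fiber of } \Sht_N \text{ over the } K_0\text{-point } (a, b) = (\theta, 0).
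\]
This is a non-empty smooth proper algebraic space of dimension $2$ over $K_0$, and hence a projective scheme \cite[Section V.4]{Knutson}. It need not be connected.

From now on all shtukas are over $K_0$-schemes $S$ and have pole $\theta$ and zero $0$. The two graphs are disjoint, so a shtuka is determined by the pair $(\cE, \varphi)$. Using $\varphi$ as an identification, we have
\begin{align}
\label{eLegs}
(z - \theta)\, \tw\cE \subseteq \cE \subseteq \tw\cE \ \text{ near } z = \theta, \qquad z\cE \subseteq \tw\cE \subseteq \cE \ \text{ near } z = 0.
\end{align}
We denote the restriction of a sheaf to the divisor $z = \zeta$ by a subscript $\zeta$, and we view it as a sheaf on $S$.

\subsection{The tangent bundle and the partial Frobenius}
Let $\cE$ be the universal shtuka over $M$. The $\cD$-stable subbundles of rank $2$ of $(\tw\cE)_\theta$ are parametrized by a smooth conic bundle over $M$, and the image of $\cE$ defines a section. Let $T_\theta$ be the pull-back of the relative tangent bundle along this section. Define $T_0$ in the same way, using the image of $z\cE$ in $(\tw\cE)_0$. We write $\omega_\theta$ and $\omega_0$ for the duals of these two line bundles. The next two lemmata are standard, but we include the short proofs.

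\begin{lemma}
\label{lTangent}
We have $T_M = T_\theta \oplus T_0$.
\end{lemma}

\begin{proof}
Let $\cE$ be a shtuka over $S$. The Frobenius of $S[\epsilon]$ factors through $S$. Hence for every deformation $\widetilde{\cE}$ of the module $\cE$ to $S[\epsilon]$, the module $\tw\widetilde{\cE}$ is canonically the trivial deformation of $\tw\cE$. To deform the shtuka is therefore the same as to deform the two modifications (\ref{eLegs}) of this fixed module, and these can be deformed independently. The level structure lifts uniquely.
\end{proof}

Given a shtuka $\cE$, let $\cE^- \subseteq \cE$ be the submodule that equals $\tw\cE$ near $z = 0$ and equals $\cE$ away from $z = 0$. The inclusion $\tw\cE^- \subseteq \cE^-$ near $z = 0$ is obtained by applying $\tau$ to the inclusion $\tw\cE \subseteq \cE$. Since $0$ is a rational point of $C$, it follows that $(\cE^-, \varphi)$ is again a shtuka with pole $\theta$ and zero $0$. It inherits the level structure, and its degree is $\deg \cE - 2$. Hence
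\[
\Phi(\cE) := (\cE^-)^- \otimes \cO_C([0])
\]
has the same degree as $\cE$, and we obtain a $K_0$-morphism $\Phi : M \rightarrow M$.

Let $\sigma$ be the automorphism of $L(z)$ that fixes $z$ and raises the elements of $L$ to the $p$-th power. For a shtuka $\cE$ over $L$, the rule $\phi(s) := \varphi(\tw s)$ defines a $\sigma$-semilinear bijection $\phi$ of the generic fiber of $\cE$. If $\Lambda_\zeta$ denotes the stalk of $\cE$ at $\zeta \in C(L)$, then
\begin{align}
\label{eStalk}
\phi(\Lambda_\zeta) = \Lambda_{\zeta^p} \quad \text{whenever } \zeta^p \notin \{\theta, 0\}.
\end{align}

\begin{lemma}
\label{lPhi}
The map $\Phi$ is injective on $M(L)$, its differential vanishes on $T_0$, and $\Phi^\ast \omega_\theta \cong \omega_\theta$.
\end{lemma}

\begin{proof}
Over $L$, passing from $\cE$ to $\cE^-$ replaces $\Lambda_0$ by $\phi(\Lambda_0)$ and changes nothing else. This can be undone, since $\phi$ is bijective. Next let $\widetilde{\cE}$ be a deformation in the direction $T_0$. Away from $z = 0$ it is the trivial deformation of $(\cE, \varphi)$. Near $z = 0$ the module $\widetilde{\cE}^-$ equals $\tw\widetilde{\cE}$, which is the trivial deformation of $\tw\cE$. So $\widetilde{\cE}^-$ is the trivial deformation of $\cE^-$. The last assertion holds because $\Phi$ changes nothing near $z = \theta$.
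\end{proof}

\subsection{Passing to rank two}
By Tsen's theorem $D \otimes_{\FF_p(z)} L(z)$ is a matrix algebra. So there is a left $\cD_L$-module $\cP$ that is a vector bundle of rank $2$ on $C_L$. The curve $U := (C \setminus R)_L$ has trivial Picard group, and $\cD_L = \mathcal{E}nd(\cP)$ on $U$. Hence we can fix an isomorphism of $\cD_L$-modules $\tw\cP \cong \cP$ on $U$. For a shtuka $\cE$ over an $L$-scheme $S$ we put
\[
\cV := \cE \otimes_{\cD_L} \cP.
\]
This is a vector bundle of rank $2$ on $C \times S = C_L \times_L S$. Over $U$ we have $\cE \cong \cV \oplus \cV$, and $\varphi$ induces a map $\tw\cV \dashrightarrow \cV$ that is an isomorphism away from $z = \theta$ and $z = 0$.

For all $\zeta \in C(L)$ we have $(\tw\cV)_{\zeta^p} = F^\ast \cV_\zeta$. Therefore
\begin{align}
\label{eFrob}
\cV_{\zeta^p} \cong F^\ast \cV_\zeta \quad \text{for all } \zeta \in U(L) \text{ with } \zeta^p \notin \{\theta, 0\}.
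\end{align}
At the two remaining points, (\ref{eLegs}) gives line bundles $A, B, A', B'$ on $S$ and exact sequences
\begin{align}
\label{eTheta}
&0 \rightarrow A \rightarrow F^\ast \cV_{\theta^{1/p}} \rightarrow B \rightarrow 0, &&0 \rightarrow B \rightarrow \cV_\theta \rightarrow A \rightarrow 0, \\
\label{eZero}
&0 \rightarrow A' \rightarrow F^\ast \cV_0 \rightarrow B' \rightarrow 0, &&0 \rightarrow B' \rightarrow \cV_0 \rightarrow A' \rightarrow 0.
\end{align}
For $S = M_L$ the two conic bundles parametrize the lines in $F^\ast \cV_{\theta^{1/p}}$ and $F^\ast \cV_0$. Thus
\begin{align}
\label{eOmega}
\omega_\theta = A \otimes B^{-1}, \qquad \omega_0 = A' \otimes B'^{-1}.
\end{align}

We will also use the following consequence of (\ref{eFrob}). Suppose that $\zeta \in \FF_{p^d}^\ast$ lies in $U$. Then $(F^d)^\ast \cV_\zeta \cong \cV_\zeta$. If $S$ is smooth over $L$, then \cite[Proposition 4.1.1]{Katz} provides an \'etale local system $\mathbb{V}_\zeta$ of $\FF_{p^d}$-vector spaces on $S$ with
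\begin{align}
\label{eLocal}
\cV_\zeta \cong \mathbb{V}_\zeta \otimes_{\FF_{p^d}} \cO_S.
\end{align}

\section{Curves on the moduli surface}
\label{sCurves}
In this section $Y$ is a smooth projective curve over $L$ and $f : Y \rightarrow M_L$ is a morphism. We write $\cE$ for the corresponding shtuka over $Y$ and we use the notation of Section \ref{sPre} with $S = Y$. The degree of $\cV_\zeta$ does not depend on $\zeta$, so it is $0$ by (\ref{eFrob}). In particular
\begin{align}
\label{eDeg}
\deg A = -\deg B, \qquad \deg A' = -\deg B'.
\end{align}

\begin{lemma}
\label{lRigid}
If the restriction of $\cE$ to the generic fiber $Y_{L(z)}$ of $C_L \times_L Y \rightarrow C_L$ is a trivial vector bundle, then $f$ is constant.
\end{lemma}

\begin{proof}
Put $E := H^0(Y_{L(z)}, \cE)$. This is a four-dimensional vector space over $L(z)$ with a right action of $D$, and $\varphi$ induces a $\sigma$-semilinear bijection $\phi$ of $E$ that commutes with $D$. A basis of $E$ trivializes $\cE$ outside finitely many divisors $z = \zeta$. Hence restriction to a point $y \in Y(L)$ identifies $(E, \phi)$ with the generic fiber of the shtuka $f(y)$.

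Let $\Lambda_\zeta(y) \subseteq E$ be the stalk of $f(y)$ at $\zeta \in C(L)$ and put
\[
\mathcal{L}_\zeta := \{\Lambda_\zeta(y) : y \in Y(L)\}.
\]
For all but finitely many $\zeta$ this set has one element. For every $\zeta$ it is bounded, in the sense that all its elements lie between two fixed lattices. Indeed, the trivialization and its inverse have poles of finite order along $z = \zeta$. We claim that $\mathcal{L}_\zeta$ is always finite. There are three cases.

\medskip
\noindent \textbf{Case I: $\zeta$ is transcendental over $\FF_p$.}
The points $\zeta^{p^n}$ with $n \in \mathbb{Z}$ are distinct, and at most one of them equals $\theta$. So we can apply (\ref{eStalk}) indefinitely either forwards or backwards. This gives bijections from $\mathcal{L}_\zeta$ to $\mathcal{L}_{\zeta'}$ for infinitely many $\zeta'$. Hence $\mathcal{L}_\zeta$ has one element.

\medskip
\noindent \textbf{Case II: $\zeta \in C(\FF_{p^d})$ and $\zeta \neq 0$.}
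By (\ref{eStalk}) every element of $\mathcal{L}_\zeta$ is preserved by $\phi^d$. Pick one such element $\Lambda$ and a uniformizer $\pi \in \FF_{p^d}(z)$ at $\zeta$. For large $n$, the set $\mathcal{L}_\zeta$ injects into the set of $\phi^d$-stable subspaces of $\pi^{-n}\Lambda/\pi^n\Lambda$. On this finite-dimensional $L$-vector space $\phi^d$ is bijective and $p^d$-linear. Its fixed vectors therefore form an $\FF_{p^d}$-structure, and the stable subspaces are those defined over $\FF_{p^d}$. There are finitely many of these.

\medskip
\noindent \textbf{Case III: $\zeta = 0$.}
The completion of $\cD$ at $0$ is the ring of $2 \times 2$ matrices over $\FF_p[[z]]$. After completing and applying an idempotent of rank one, we may regard the elements of $\mathcal{L}_0$ as lattices $\Lambda$ in a two-dimensional vector space over $L((z))$. By (\ref{eLegs}), $\phi(\Lambda)$ is a sublattice of colength one in $\Lambda$. Now $\phi$ acts on the tree of homothety classes of lattices, and it moves the class of $\Lambda$ to a neighbor. An automorphism of a tree that moves some vertex to a neighbor either inverts an edge or translates along an axis by one step. In both cases, every vertex that is moved to a neighbor lies on that edge or axis. Since $\mathcal{L}_0$ is bounded, it is finite.

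\medskip
This proves the claim. So only finitely many shtukas occur among the $f(y)$, and each of them has finitely many level structures. Therefore $f$ has finite image and is constant.
\end{proof}

\begin{proposition}
\label{pStable}
If $f$ is not constant, then $\cV_\zeta$ is stable for all but finitely many $\zeta \in C(L)$.
\end{proposition}

\begin{proof}
Take $\zeta \in \FF_{p^d}^\ast$ in $U$. Since $(F^d)^\ast \cV_\zeta \cong \cV_\zeta$, a line subbundle of positive degree would give line subbundles of arbitrarily large degree. So $\cV_\zeta$ is semistable. Semistability and geometric stability are open conditions \cite[Proposition 2.3.1]{HL}. Hence the geometric generic fiber $\cV_{\overline{\eta}}$ is semistable, and it suffices to show that it is stable.

Suppose that it is not. Let $J$ be the Jacobian of $Y$. Then $\cV_{\overline{\eta}}$ is an extension of two line bundles $Q_1, Q_2 \in J(\overline{L(z)})$. Let $\Sigma \subseteq C_L \times_L J$ be the Zariski closure of the images of the two points $(z, Q_1)$ and $(z, Q_2)$. It has at most two irreducible components, and each is a curve that dominates $C_L$. For all but finitely many $\zeta$, the bundle $\cV_\zeta$ is strictly semistable and the fiber of $\Sigma$ over $\zeta$ is the set of its Jordan--H\"older factors.

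For every line bundle $Q$ on $Y$ we have $F^\ast Q = Q^{\otimes p}$. Hence (\ref{eFrob}) shows that the $L$-morphism
\[
\psi : C_L \times_L J \rightarrow C_L \times_L J, \qquad (\zeta, Q) \mapsto (\zeta^p, Q^{\otimes p})
\]
maps $\Sigma$ onto itself. So $\psi^2$ induces an endomorphism $g$ of the normalization $\Sigma'$ of any component of $\Sigma$. The projection to $C_L$ shows that $\deg g = p^2$. Let $h$ be the degree of the pull-back to $\Sigma'$ of a symmetric ample line bundle on $J$. As $g$ lies over multiplication by $p^2$ on $J$, we get
\[
p^2 h = \deg(g) \cdot h = p^4 h.
\]
Thus $h = 0$ and $\Sigma' \rightarrow J$ is constant. We conclude that $Q_1$ and $Q_2$ lie in $J(L)$ and are killed by $p^2 - 1$.

Choose a finite cover $Y_1 \rightarrow Y$ on which $Q_1$ and $Q_2$ become trivial. The space $H^1(Y_1, \cO_{Y_1})$ is the sum of a part on which Frobenius is nilpotent and a part spanned by the classes of \'etale Artin--Schreier covers. So there is a finite cover $Y_2 \rightarrow Y_1$ by a smooth projective curve that kills $H^1(Y_1, \cO_{Y_1})$. The pull-back of $\cV_{\overline{\eta}}$ to $Y_2$ is then trivial. Since $H^0$ commutes with field extensions, the pull-back of $\cE$ to $(Y_2)_{L(z)}$ is trivial too. By Lemma \ref{lRigid} the map $Y_2 \rightarrow M_L$ is constant, which is a contradiction.
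\end{proof}

\begin{corollary}
\label{cPositive}
Suppose that $f$ is not constant. Then
\begin{itemize}
\item[(i)] $\cV_\theta$ is stable and $\deg B < 0$;
\item[(ii)] $\deg f^\ast \omega_\theta > 0$ and $\deg f^\ast \omega_0 \geq 0$;
\item[(iii)] if $\zeta = \theta^{1/p^n}$ and $m \geq n \geq 1$, then $(F^m)^\ast \cV_\zeta$ is not semistable.
\end{itemize}
\end{corollary}

\begin{proof}
By (\ref{eFrob}) we have $(F^n)^\ast \cV_\theta \cong \cV_{\theta^{p^n}}$, and this is stable for large $n$ by Proposition \ref{pStable}. So $\cV_\theta$ is stable, and its subbundle $B$ has negative degree. This proves (i).

From (\ref{eOmega}) and (\ref{eDeg}) we get $\deg f^\ast \omega_\theta = -2 \deg B > 0$. By (\ref{eZero}) the line bundle $F^\ast B'$ is a subbundle of $F^\ast \cV_0$, so it has a non-zero map to $B'$ or to $A'$. Hence $p \deg B' \leq |\deg B'|$, which forces $\deg B' \leq 0$. This proves (ii).

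Finally, (\ref{eFrob}) gives $(F^n)^\ast \cV_\zeta \cong F^\ast \cV_{\theta^{1/p}}$ for $\zeta = \theta^{1/p^n}$. By (\ref{eTheta}) this bundle contains $A$, which has positive degree. This implies (iii).
\end{proof}

\begin{proposition}
\label{pIso}
If $Y$ is isotrivial, then $f$ is constant.
\end{proposition}

\begin{proof}
Write $Y = Y_0 \otimes_k L$ and suppose that $f$ is not constant. Choose an automorphism $\gamma$ of $L$ over $k$ with $\gamma(\theta) = \theta + 1$. It acts on the scheme $Y$ through the second factor. Let $\cV'$ be the pull-back of $\cV$ under $\mathrm{id}_C \times \gamma$, so that
\[
\cV'_{\gamma(\zeta)} = \gamma^\ast \cV_\zeta \quad \text{for all } \zeta \in C(L).
\]
Then $\cV'_\zeta$ is stable of degree $0$ for all but finitely many $\zeta$. Since $\gamma$ commutes with $F$, the bundle $\cV'$ satisfies (\ref{eFrob}) with $\theta + 1$ in place of $\theta$.

Let $\zeta \in k^\ast$ be a point of $U$. As $Y_0$ is proper, the local system $\mathbb{V}_\zeta$ in (\ref{eLocal}) is pulled back from $Y_0$, see \cite[Expos\'e X, Corollaire 1.8]{SGA1}. So $\cV_\zeta$ is pulled back from $Y_0$ as well, and therefore $\cV'_\zeta \cong \cV_\zeta$. This holds for infinitely many $\zeta$. By semicontinuity we find that $\Hom(\cV_\zeta, \cV'_\zeta) \neq 0$ for all $\zeta \in C(L)$. A non-zero map between stable bundles of the same slope is an isomorphism, so
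\[
\cV_\zeta \cong \cV'_\zeta \quad \text{for all but finitely many } \zeta \in C(L).
\]

Now take $\zeta = \theta^{1/p^n}$ with $n$ large. None of the elements $\theta^{p^i}$ with $i \in \mathbb{Z}$ is equal to $\theta + 1$. Hence
\[
(F^{2n})^\ast \cV_\zeta \cong (F^{2n})^\ast \cV'_\zeta \cong \cV'_{\theta^{p^n}}.
\]
The right hand side is stable, while the left hand side is not semistable by Corollary \ref{cPositive}(iii). This is the desired contradiction.
\end{proof}

\section{Proof of Theorem \ref{tMain}}
\label{sProof}
We first show that the conditions (A), (B) and (C) hold for every component of $M$. Then we select a component with a dense set of rational points.

\subsection{The three conditions}
\label{ssConditions}
Let $K \subseteq L$ be a finite separable extension of $K_0$ and let $X$ be a geometrically connected component of $M_K$. We may take $\overline{K} = L$ and $\partial = d/d\theta$.

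\medskip
\noindent \textbf{Condition (A).}
By Lemma \ref{lTangent} the cotangent bundle of $X$ is $\omega_\theta \oplus \omega_0$. Corollary \ref{cPositive}(ii) shows that both summands are nef and that the canonical bundle has positive degree on every curve. By the classification of surfaces, a nef canonical bundle is semiample in every characteristic \cite{Badescu}. The morphism defined by a large multiple contracts no curve, so the canonical bundle is ample.

\medskip
\noindent \textbf{Condition (B).}
Let $Z_0$ be a variety over $k$, which we may take to be affine, and suppose that there is a non-constant rational map from $Z_0 \otimes_k L$ to $X_L$. The set $Z_0(k)$ is dense in $Z_0 \otimes_k L$, so it contains two points of the domain of definition with different images. These two points lie on an irreducible curve in $Z_0$. Its smooth projective model contradicts Proposition \ref{pIso}.

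In particular $X_L$ contains no rational curve. Hence every rational map from an abelian variety $G$ to $X_L$ is a morphism \cite[Corollary 1.44]{Debarre}. Suppose that it is not constant, and choose a smooth projective curve $Y \rightarrow G$ on which it is not constant. Let $\zeta \in k^\ast$ be a point of $U$. The fundamental group of $G$ is abelian, so over a finite extension of the coefficient field the local system $\mathbb{V}_\zeta$ on $G$ has an invariant line. By (\ref{eLocal}) the bundle $\cV_\zeta$ on $G$ contains a torsion line bundle. Its pull-back to $Y$ is therefore not stable. This happens for infinitely many $\zeta$, contrary to Proposition \ref{pStable}.

\medskip
\noindent \textbf{Condition (C).}
Let $Z \rightarrow X_{K'}$ be as in (C) and let $\cE$ be the corresponding shtuka over $Z$. Suppose that $\partial$ extends to a derivation $\xi$ of $\cO_Z$. Extend $\xi$ to $C \times Z$ by letting it kill $\cO_C$, so that $\xi(z - \theta) = -1$. Since $\xi$ kills all functions that are pulled back by $\mathrm{id}_C \times F$, the formula
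\[
\nabla(u \cdot \tw s) := \xi(u) \cdot \tw s \qquad (u \in \cO_{C \times Z},\ s \in \cE)
\]
defines an additive endomorphism $\nabla$ of $\tw\cE$ that satisfies the Leibniz rule.

Near $z = \theta$ we have $\cE \subseteq \tw\cE$. Consider there the map
\[
\rho : \cE \rightarrow \tw\cE/\cE, \qquad s \mapsto \nabla(s) \bmod \cE.
\]
It is $\cO_{C \times Z}$-linear by the Leibniz rule. Its target is killed by $z - \theta$, so it factors through $\cE_\theta$. For a local section $s$ of $\tw\cE$ we have $(z - \theta)s \in \cE$ and
\[
\rho((z - \theta)s) = (z - \theta)\nabla(s) - s \equiv -s \bmod \cE.
\]
Hence $\rho : \cE_\theta \rightarrow \tw\cE/\cE$ is a surjection of vector bundles on $Z$.

Choose a smooth projective curve $Y \rightarrow Z_L$ whose map to $X_L$ is not constant. On $Y$ we obtain a surjection $\cV_\theta \oplus \cV_\theta \rightarrow B \oplus B$. This is impossible, because $\cV_\theta$ is stable of degree $0$ and $\deg B < 0$ by Corollary \ref{cPositive}(i).

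\subsection{A dense orbit}
\begin{lemma}
\label{lPoint}
There are a finite separable extension $K/K_0$ and a point $P \in M(K)$ that is not periodic under $\Phi$.
\end{lemma}

\begin{proof}
Spread out $M$ and $\Phi$ to a smooth projective scheme $\cM$ with an endomorphism $\Phi$ over a non-empty open subset of $\Spec \FF_p[\theta]$. By Lemma \ref{lPhi} the relative differential of $\Phi$ has rank at most one at every point. Choose a closed point $x$ of $\cM$, with residue field $\kappa$. Let $O$ be the unramified extension with residue field $\kappa$ of the henselization of $\FF_p[\theta]$ at the image of $x$, and let $\mathfrak{m}$ be its maximal ideal. The fraction field of $O$ is separable algebraic over $K_0$.

The lifts of $x$ to $\cM(O/\mathfrak{m}^2)$ form an affine space under the tangent space at $x$, and $\Phi$ acts on their differences through its differential. So $\Phi$ is not injective on the finite set $\cM(O/\mathfrak{m}^2)$, and hence it is not surjective. Take an element outside the image and lift it to $P \in \cM(O)$ by Hensel's lemma. Then $P$ does not lie in $\Phi(\cM(O))$, so $P$ is not periodic.
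\end{proof}

Take $K$ and $P$ as in Lemma \ref{lPoint} and let $X$ be the connected component of $M_K$ containing $P$. It is geometrically connected because it has a rational point. Hence $X$ satisfies (A), (B) and (C).

Since $\Phi$ is injective on $M(L)$, it permutes the components of $M_L$. So some iterate $\Psi := \Phi^m$ maps $X$ to itself. Injectivity also shows that the points
\[
P, \Psi(P), \Psi^2(P), \ldots \in X(K)
\]
are distinct. Suppose that they are not Zariski dense. Their closure in $X_L$ then has dimension one, and $\Psi$ permutes its one-dimensional components. Let $Y$ be the normalization of one of these components. Some iterate of $\Psi$ induces an endomorphism $g$ of $Y$.

By Lemma \ref{lPhi} and Corollary \ref{cPositive}(ii), the pull-back of $\omega_\theta$ to $Y$ has positive degree and is preserved by $g^\ast$. Hence $\deg g = 1$. By condition (B) the genus of $Y$ is at least $2$, so the automorphism $g$ has finite order. But the image of $Y$ contains one of the points $\Psi^n(P)$, and this point is not periodic. This contradiction shows that $X(K)$ is Zariski dense and completes the proof of Theorem \ref{tMain}. \qed

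\medskip
We remark that $\Psi$ is inseparable, so $\deg \Psi > 1$. Together with $\Psi^\ast \omega_\theta \cong \omega_\theta$ this shows that $\omega_\theta$ has self-intersection $0$. The cotangent bundle of $X$ is therefore not ample, in agreement with the theorem of Gillet and R\"ossler.

\section{Proof of Theorem \ref{tEvery}}
Let $X$ and $K$ be as in Section \ref{sProof} and let $W$ be the Weil restriction of $X$ from $K$ to $K_0$. Since $K/K_0$ is separable, $W$ is a smooth projective variety over $K_0$, and over a finite separable extension it becomes a product of geometrically connected components of $M$. These components satisfy (A), (B) and (C) by Section \ref{ssConditions}.

Condition (A) passes to products. So do (B) and (C), because a non-constant map to a product is non-constant in some factor. Furthermore, each of the three conditions holds over a field if and only if it holds over a finite separable extension. Hence $W$ satisfies (A), (B) and (C) over every finite separable extension of $K_0$. The set $W(K_0) = X(K)$ is infinite. Every global function field of characteristic $p$ is a finite separable extension of a field $\FF_p(\theta)$, and the theorem follows. \qed

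\begin{thebibliography}{99}
\bibitem{AV92} D. Abramovich and J. F. Voloch, Toward a proof of the Mordell--Lang conjecture in characteristic $p$, \emph{Internat. Math. Res. Notices} (1992), no. 5, 103--115.

\bibitem{AV96} D. Abramovich and J. F. Voloch, Lang's conjectures, fibered powers, and uniformity, \emph{New York J. Math.} 2 (1996), 20--34.

\bibitem{Badescu} L. B\u{a}descu, \emph{Algebraic surfaces}, Springer, 2001.

\bibitem{Debarre} O. Debarre, \emph{Higher-dimensional algebraic geometry}, Springer, 2001.

\bibitem{Drinfeld} V. G. Drinfeld, Varieties of modules of $F$-sheaves, \emph{Funct. Anal. Appl.} 21 (1987), 107--122.

\bibitem{Gasbarri} C. Gasbarri, On some differences between number fields and function fields, arXiv:1606.06517.

\bibitem{GR} H. Gillet and D. R\"ossler, Rational points of varieties with ample cotangent bundle over function fields of positive characteristic, arXiv:1312.6008; published version in \emph{Math. Ann.} 371 (2018).

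\bibitem{SGA1} A. Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental (SGA 1)}, Lecture Notes in Math. 224, Springer, 1971.

\bibitem{Hrushovski} E. Hrushovski, The Mordell--Lang conjecture for function fields, \emph{J. Amer. Math. Soc.} 9 (1996), 667--690.

\bibitem{HL} D. Huybrechts and M. Lehn, \emph{The geometry of moduli spaces of sheaves}, second edition, Cambridge University Press, 2010.

\bibitem{Katz} N. M. Katz, $p$-adic properties of modular schemes and modular forms, in: \emph{Modular functions of one variable III}, Lecture Notes in Math. 350, Springer, 1973, 69--190.

\bibitem{Knutson} D. Knutson, \emph{Algebraic spaces}, Lecture Notes in Math. 203, Springer, 1971.

\bibitem{Lafforgue} L. Lafforgue, Chtoucas de Drinfeld et conjecture de Ramanujan--Petersson, \emph{Ast\'erisque} 243 (1997).

\bibitem{Lang} S. Lang, Higher dimensional diophantine problems, \emph{Bull. Amer. Math. Soc.} 80 (1974), 779--787.

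\bibitem{Laszlo} Y. Laszlo, A non-trivial family of bundles fixed by the square of Frobenius, \emph{C. R. Acad. Sci. Paris S\'er. I Math.} 333 (2001), 651--656.

\bibitem{Lau} E. Lau, On degenerations of $\mathcal{D}$-shtukas, \emph{Duke Math. J.} 140 (2007), 351--389.

\bibitem{Rossler} D. R\"ossler, Strongly semistable sheaves and the Mordell--Lang conjecture over function fields, arXiv:1412.7303.

\bibitem{Samuel} P. Samuel, Compl\'ements \`a un article de Hans Grauert sur la conjecture de Mordell, \emph{Publ. Math. IH\'ES} 29 (1966), 55--62.

\bibitem{Shioda} T. Shioda, An example of unirational surfaces in characteristic $p$, \emph{Math. Ann.} 211 (1974), 233--236.

\bibitem{Voloch} J. F. Voloch, Diophantine geometry in characteristic $p$: a survey, in: \emph{Arithmetic geometry (Cortona, 1994)}, Cambridge University Press, 1997, 260--278.

\bibitem{Xie} J. Xie, Recent progress on the geometric Bombieri--Lang conjecture, arXiv:2607.02165.

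\bibitem{XY} J. Xie and X. Yuan, Partial heights, entire curves, and the geometric Bombieri--Lang conjecture, arXiv:2305.14789.
\end{thebibliography}

\end{document}
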